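\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\C{{\mathbb C}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[Connections with the same Wilson loops]{Dirac operators and
connections with the same Wilson loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $M$ be a closed real-analytic manifold of negative
curvature and of any dimension. We determine when two analytic unitary
connections, of any rank, have the same traces of holonomy along all closed
geodesics. This happens exactly when, up to common composition factors, they
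are the two connections attached to the square of an operator of Dirac type.
For smooth data we show that they are stably related by one transformation of
degree one.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 2$
with negative sectional curvature. By a {\it connection} $E$ we mean a complex
vector bundle over $M$ together with a covariant derivative, not necessarily
unitary. Its {\it Wilson loops} are the traces of parallel transport along the
primitive closed geodesics. A unitary connection is transparent precisely when
it has the Wilson loops of the trivial connection of the same rank. The
description of transparent connections is thus a special case of the
{\it holonomy inverse problem}: when do two unitary connections have the same
Wilson loops?

On surfaces, Paternain found non-trivial transparent connections \cite{P1} and
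proved that, for the group $SU(2)$, all of them arise from the trivial one by
B\"acklund transformations \cite{P2}. Higgs fields were added in \cite{P3}. In
higher dimensions the known results mostly give conditions for uniqueness up to
gauge. Guillarmou, Paternain, Salo and Uhlmann \cite{GPSU} isolated twisted
conformal Killing tensors as the obstruction. Ceki\'c and Lefeuvre proved
uniqueness near generic connections, for flat connections, for sums of line
bundles and for connections of small curvature \cite{CL1}, and later for
connections of low rank \cite{CL2}. They conjectured uniqueness in odd
dimensions \cite{CL1} and gave counterexamples in even dimensions \cite{CL2}.
To our knowledge, no description of all the pairs with equal Wilson loops was
available in any dimension $n\geq 3$.

Two mechanisms produce equal Wilson loops. The first is that traces are
additive in exact sequences, so the Wilson loops of $E$ only depend on the
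formal sum $[E]$ of its composition factors. The second comes from Clifford
multiplication.

\begin{Definition}{\rm Two connections $W^+,W^-$ form a {\it Dirac pair} if
there are maps $c(v):W^{\pm}_x\to W^{\mp}_x$, linear in $v\in T_xM$, such that
$c(v)^2=|v|^2$ and $c(\dot\gamma)$ is parallel along every geodesic $\gamma$.}
\label{def:dirac}
\end{Definition}

The two members of a Dirac pair have conjugate holonomies along closed
geodesics. Dirac pairs can be listed without solving any differential equation.
They are the connections determined by the operators $D^-D^+$ and $D^+D^-$,
where $D$ is an arbitrary graded operator of Dirac type (Lemma
\ref{lemma:param}). The B\"acklund transformations of \cite{P2} are examples.

We prove that for real-analytic data there is no third mechanism. Our main
result, Theorem \ref{theorem:main}, says that {\it two unitary connections $E$
and $F$ have the same Wilson loops if and only if there are a Dirac pair
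$W^{\pm}$ and a connection $G$ with}
\[[W^+]=[E]+[G],\qquad [W^-]=[F]+[G].\]
The dimension, the rank and the topology of the bundles are arbitrary. The
auxiliary connections $G$ and $W^\pm$ are not required to be unitary. For
smooth data we obtain a less explicit answer: $E\oplus G$ and $F\oplus G$ are
intertwined, for some $G$, by a map of degree one in $v$ (Theorem
\ref{theorem:smooth}).

The proof starts from a map intertwining $E$ and $F$ which is polynomial in
$v$. This map degenerates only on the complex null cone. In \cite{P2} its
image there is a holomorphic line bundle on the surface, and this is what allows
one to lower the degree. In higher dimensions one gets sheaves on a family of
quadrics, and these do not come from connections on $M$. We show that they
nevertheless define virtual connections, well defined modulo Dirac pairs. The
key point is Lemma \ref{lemma:key}.

Several ingredients are adapted from classical algebra. These are the
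linearisation trick of Higman \cite{H}, the linear resolutions of truncated
modules \cite{EG}, and the appearance of Clifford modules as high syzygies over
a quadric \cite{E,S,BEH}. The main result can be read as an analogue for
connections of the exact sequences of Atiyah, Bott and Shapiro \cite{ABS} and
Swan \cite{S}.

\section{Preliminary results}
\label{prelim}

Let $SM$ be the unit sphere bundle and $X$ the geodesic vector field on $TM$.
We write $T$, $T^*$ and $\Lambda$ for the complexified tangent, cotangent and
exterior algebra bundles, with the Levi-Civita connection. Given a connection
$E$, we also write $X$ for covariant differentiation along the geodesic flow of
functions $s(x,v)\in E_x$. A map $u(x,v):E_x\to F_x$ is {\it invariant} if
$Xu=0$ for the connection $\Hom(E,F)$. This means that $u$ intertwines parallel
transport along geodesics. A map on $SM$ has {\it degree} $\leq N$ if it is the
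restriction of a polynomial in $v$ of degree $\leq N$.

We shall use the following two results. (For the second, one may pass to the
orientation cover.)

\begin{Theorem}\cite[Theorem 1.3]{CL1} If two unitary connections $E$ and $F$
have the same Wilson loops, there is a smooth invariant unitary isomorphism
$u(x,v):E_x\to F_x$ defined on $SM$.
\label{theorem:livsic}
\end{Theorem}

\begin{Theorem}\cite[Theorem 4.1]{GPSU} For a unitary connection, every smooth
solution of $Xu=0$ on $SM$ has finite degree.
\label{theorem:finite}
\end{Theorem}

Together they give an invariant $u$ such that $u$ and $u^{-1}=u^*$ have finite
degree.

\begin{Lemma} Let $u$ be invariant and of finite degree. Its even and odd parts
in $v$ are restrictions of invariant homogeneous polynomials on $TM$. These are
real-analytic if $g$ and the connections are.
\label{lemma:hom}
\end{Lemma}

\begin{proof} The flip $v\mapsto -v$ reverses the flow, so both parts are
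invariant. Multiplying lower order terms by powers of $|v|^2$ turns each into a
homogeneous polynomial $p$, and $Xp=0$ on $TM$ by homogeneity. Regard
$p\mapsto Xp$ as a first order operator on $M$. Its symbol at $\xi\neq 0$ is
multiplication by the linear form $\xi(v)$, which is injective. Analytic
elliptic regularity gives the last claim.
\end{proof}

A parallel bundle map has constant rank. Hence connections and parallel maps
form an abelian category in which every object has finite length. Its
Grothendieck group $\cK$ is free abelian on the irreducible connections, and the
class $[E]\in\cK$ is the sum of the composition factors of $E$. Unitary
connections are direct sums of irreducible ones, so two of them have the same
class only if they are gauge equivalent.

When $M$ is real-analytic, let $R$ be the ring of complex-valued real-analytic
functions on it. We need the following standard facts.
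\begin{itemize}
\item[(R1)] $R$ is Noetherian.
\item[(R2)] Taking sections identifies analytic vector bundles with finitely
generated projective $R$-modules.
\item[(R3)] An $n$-th syzygy of a finitely generated $R$-module is projective.
\end{itemize}
Indeed, $M$ has a basis of Stein neighbourhoods in its complexification
\cite{G}, and (R1) is Frisch's theorem \cite{F}. Cartan's Theorems A and B
identify finitely generated $R$-modules with coherent sheaves. This gives (R2),
and also (R3), because the local rings are regular of dimension $n$. We use the
same letter for a bundle and its module of sections. By (R2) every analytic
bundle is a summand of a trivial one, so it has an analytic covariant derivative.

\section{Lowering degree by stabilisation}

In this section the data are only assumed to be smooth. We show that the degree
of an invariant map can always be lowered if the bundles are allowed to grow.
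Contraction with $v$ is denoted by $\iota_v$.

\begin{Lemma} Let $p:E\to F$ be an invariant homogeneous polynomial of degree
$N\geq 2$. Then $p=\sigma p'$, where $p':E\to G$ and $\sigma:G\to F$ are
invariant homogeneous polynomials of degrees $N-1$ and $1$, for some connection
$G$.
\label{lemma:factor}
\end{Lemma}

\begin{proof} Let $d_V$ be the exterior derivative in the variable $v$. On
$k$-forms with coefficients homogeneous of degree $m$ we have
$\iota_vd_V+d_V\iota_v=m+k$. Put $p_1:=d_Vp/N$, so that $\iota_vp_1=p$. Then
$\iota_vXp_1=Xp=0$, and therefore
\[Xp_1=\iota_v\omega,\qquad \omega:=d_V(Xp_1)/(N+1).\]
Since $\omega$ has degree $N-1$, there is a bundle map
$\hat\omega:T^{\otimes(N-1)}\otimes E\to\Lambda^2T^*\otimes F$ with
$\omega(v)e=\hat\omega(v^{\otimes(N-1)}\otimes e)$. On
$G:=(T^*\otimes F)\oplus(T^{\otimes(N-1)}\otimes E)$ consider the covariant
derivative
\[\nabla^G_v(\alpha,\tau):=(\nabla_v\alpha-\iota_v\hat\omega\tau,\nabla_v\tau).\]
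The map $p'(v)e:=(p_1(v)e,v^{\otimes(N-1)}\otimes e)$ is invariant because
$Xp_1=\iota_v\omega$. The map $\sigma(v)(\alpha,\tau):=\iota_v\alpha$ is
invariant because $\iota_v^2=0$. Clearly $\sigma p'=p$.
\end{proof}

\begin{Theorem} Two smooth unitary connections $E$ and $F$ have the same Wilson
loops if and only if, for some connection $G$, there is an invariant isomorphism
$E\oplus G\to F\oplus G$ over $SM$ of degree $\leq 1$.
\label{theorem:smooth}
\end{Theorem}

\begin{proof} The condition is plainly sufficient. If the Wilson loops agree,
Section \ref{prelim} gives an isomorphism $u$ over $SM$ which is a sum of
invariant homogeneous polynomials of degree $\leq N$. If $N\geq 2$, write
$u=u'+\sigma p'$, where $\sigma p'$ is the term of degree $N$, factorised as in
Lemma \ref{lemma:factor}. The map
\[\begin{pmatrix}u'&-\sigma\\ p'&\Id\end{pmatrix}
=\begin{pmatrix}\Id&-\sigma\\ 0&\Id\end{pmatrix}
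\begin{pmatrix}u&0\\ p'&\Id\end{pmatrix}:E\oplus G\to F\oplus G\]
is invertible over $SM$, and it is a sum of invariant homogeneous polynomials of
degree $\leq N-1$. Now iterate.
\end{proof}

Maps of degree one are still subject to a differential equation and to an
invertibility condition. The rest of the paper replaces them by a class that can
be written down.

\section{The B\"acklund transformation of a Dirac operator}
\label{dirac}

From now on $M$, $g$ and all bundles, covariant derivatives and bundle maps are
real-analytic. The group $\cK$ is formed from analytic connections.

A {\it Clifford module} is a graded bundle $W=W^+\oplus W^-$ with odd
endomorphisms $c(v)$, linear in $v$, such that $c(v)^2=|v|^2$. We write
$c_i=c(e_i)$ for a local orthonormal frame $e_1,\dots,e_n$. There is always a
covariant derivative $\nabla^0$ on $W$ that preserves the grading and satisfies
$\nabla^0c=0$. To see this, let $Cl$ be the bundle of Clifford algebras, with its
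usual local basis $e_I$. The map $s\mapsto 2^{-n}\sum_Ie_I\otimes c(e_I)^{-1}s$
makes $W$ a summand of the Clifford module $Cl\otimes W$, and we may project a
tensor product connection.

\begin{Lemma} The covariant derivatives that make a Clifford module $(W,c)$ into
a Dirac pair are exactly
\begin{equation}
\nabla_v=\nabla^0_v+c(v)Z+Zc(v),
\label{eq:Z}
\end{equation}
where $Z$ is an arbitrary odd endomorphism of $W$.
\label{lemma:param}
\end{Lemma}

\begin{proof} Write $\nabla=\nabla^0+B$ with $B(v)=\sum v_iB_i$ even. Then $c$
is invariant if and only if $[c(v),B(v)]=0$. This holds for (\ref{eq:Z}) because
$c(v)^2$ is a scalar.

For the converse, define operators on $\End W$ as follows: $\delta_i$ is the
graded commutator with $c_i$, $\epsilon_i$ is left multiplication by $c_i/2$,
and $\nu:=\sum\epsilon_i\delta_i$. The $\delta_i$ anticommute, and
$\delta_i\epsilon_j+\epsilon_j\delta_i$ is $1$ if $i=j$ and $0$ otherwise. Hence
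$\delta_j\nu=(\nu+1)\delta_j$. Suppose $\nu Y=\lambda Y$ with $Y\neq 0$. A
longest non-zero product $\delta_{j_1}\cdots\delta_{j_m}Y$ is killed by $\nu$,
so $\lambda=m\in\{0,\dots,n\}$. Thus there is a polynomial $f$ with constant
coefficients such that $f(\nu+1)(\nu+1)=1$.

The condition $[c(v),B(v)]=0$ reads $\delta_iB_j=-\delta_jB_i$. It gives
\[\delta_j\sum_i\epsilon_iB_i=B_j-\sum_i\epsilon_i\delta_jB_i=(\nu+1)B_j.\]
So $Z:=f(\nu)\sum_i\epsilon_iB_i$ is odd, independent of the frame, and
satisfies $\delta_jZ=B_j$.
\end{proof}

Every odd first order operator with leading part $\sum c_i\nabla^0_{e_i}$ has
the form $D=\sum c_i\nabla^0_{e_i}+2Z$. Squaring shows that (\ref{eq:Z}) is the
unique covariant derivative for which $D^2-\mbox{\rm trace}\,\nabla^2$ has order
zero (cf. \cite[Chapters 2 and 3]{BGV}). Passing from $W^+$ to $W^-$ therefore
amounts to exchanging the factors in $D^-D^+$. This is our B\"acklund
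transformation. The maps $a:SM\to SU(2)$ used in \cite{P2} are linear in $v$, so
they fit Definition \ref{def:dirac} with $c=a$ on $W^+$ and $c=a^*$ on $W^-$.

\begin{Remark}{\rm The transformation changes the gauge class of some unitary
connections in every dimension. In particular, the uniqueness conjectured in
\cite{CL1} cannot hold in all ranks.

Take $W=\Lambda\oplus\Lambda$ with $c(v)=v\wedge{}+\iota_v$, graded by parity.
Let $w$ be a complex vector field equal to $(e_1+ie_2)/\sqrt2$ at a point $x_0$.
Put $\beta=(1,0)$, $\alpha=(0,w)$ and $Z=t(\alpha\beta^*-\beta\alpha^*)$ with
$t$ real. Then (\ref{eq:Z}) is unitary. With $a_j=c_j\alpha$ and $b_j=c_j\beta$,
the term $B_j$ equals $t(a_j\beta^*-\beta a_j^*)$ on $W^+$ and
$t(\alpha b_j^*-b_j\alpha^*)$ on $W^-$. At $x_0$ we have $a_2=ia_1$, while
$b_1,b_2$ are orthonormal. Hence $[B_1,B_2]$ equals
$2it^2(a_1a_1^*-\beta\beta^*)$ on $W^+$ and $t^2(b_2b_1^*-b_1b_2^*)$ on $W^-$.
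The curvatures of $W^+$ and $W^-$ on $(e_1,e_2)$ have operator norms $2t^2+O(t)$
and $t^2+O(t)$, which differ for large $t$.}
\end{Remark}

Let $\cD\subset\cK$ be the set of differences $[W^+]-[W^-]$ of Dirac pairs. It
is a subgroup, since we can take direct sums and reverse the grading. We write
$\equiv$ for equality modulo $\cD$. For example, any connection $E$ satisfies
\begin{equation}
[\Lambda^{\rm even}\otimes E]\equiv[\Lambda^{\rm odd}\otimes E].
\label{eq:derham}
\end{equation}

The next lemma shows that Dirac pairs also account for an exchange of factors in
which neither factor need be invertible.

\begin{Lemma} Let $\sigma(v):E\to F$ be invariant and linear in $v$, and let
$h:F\to E$ be any bundle map. Let $E'$ and $F'$ be the same bundles with the
covariant derivatives $\nabla^E_v+h\sigma(v)$ and $\nabla^F_v+\sigma(v)h$. Then
\[[E']-[F']\equiv[E]-[F].\]
\label{lemma:key}
\end{Lemma}

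\begin{proof} We first construct a Dirac pair, a parallel injection
$I:E\to W^+$ and a parallel surjection $J:W^-\to F$ such that
\begin{equation}
J\,c(v)\,I=\sigma(v).
\label{eq:dilate}
\end{equation}
Set
\[W^+:=(\Lambda^{\rm even}\otimes E)\oplus(\Lambda^{\rm odd}\otimes F),\qquad
W^-:=(\Lambda^{\rm odd}\otimes E)\oplus(\Lambda^{\rm even}\otimes F),\]
with $c(v)=v\wedge{}+\iota_v$ acting on $\Lambda$. Let $\nabla^0$ be the tensor
product connection and let $I(e):=1\otimes e$. Define $J(w\otimes e):=\sigma(w)e$
on $\Lambda^1\otimes E$, $J(1\otimes f):=f$ on $\Lambda^0\otimes F$, and $J:=0$
on the other summands. Then (\ref{eq:dilate}) holds, but $J$ need not be
parallel for $\nabla^0$.

Put $\varphi(v,w):=(\nabla_v\sigma)(w)$. Invariance of $\sigma$ says that
$\varphi(v,v)=0$. Define $B(v)$ to be zero on $\Lambda\otimes F$, and for
$a\in\Lambda^k$ set
\[B(v)(a\otimes e):=(-1)^{k-1}\sum_j\iota_{e_j}a\otimes\varphi(v,e_j)e
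\ \in\Lambda^{k-1}\otimes F.\]
This preserves $W^{\pm}$. It commutes with $c(v)$, because
$c(v)\iota_{e_j}+\iota_{e_j}c(v)=v_j$ and $\varphi(v,v)=0$. So
$\nabla:=\nabla^0+B$ defines a Dirac pair. Since $BI=0$, the map $I$ is parallel
for $\nabla$. The maps $\nabla^0_vJ$ and $JB(v)$ both send
$w\otimes e\in\Lambda^1\otimes E$ to $\varphi(v,w)e$ and vanish on the other
summands. Hence $J$ is parallel for $\nabla$ as well.

Now let $Z:=IhJ$ on $W^-$ and $Z:=0$ on $W^+$. Then
$\nabla':=\nabla+cZ+Zc$ defines a second Dirac pair. On $W^+$ the difference
$\nabla'-\nabla=IhJc$ takes values in $I(E)$. Thus $\nabla'$ preserves $I(E)$
and agrees with $\nabla$ on the quotient. By (\ref{eq:dilate}) it induces $E'$
on $I(E)$. On $W^-$ the difference $cIhJ$ vanishes on $\ker J$, and by
(\ref{eq:dilate}) the quotient is $F'$. Therefore
\[[W^+,\nabla']-[W^+,\nabla]=[E']-[E],\qquad
[W^-,\nabla']-[W^-,\nabla]=[F']-[F].\]
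Subtracting these identities proves the lemma.
\end{proof}

\section{An Euler characteristic}
\label{euler}

Let $\cP=\bigoplus_{j\geq0}\cP_j$ be the ring of analytic functions on $TM$ that
are polynomial in $v$, graded by degree. It is the symmetric algebra of $T^*$
over $R$, so it is Noetherian by (R1). The vector field $X$ is a derivation of
$\cP$ of degree one, and it kills $q:=|v|^2$. Tensor products are taken over
$R$. For a graded module $N$ we put $N(k)_j=N_{j+k}$ and
$N_{\geq k}=\bigoplus_{j\geq k}N_j$.

\begin{Definition}{\rm An {\it $X$-module} is a finitely generated graded
$\cP$-module $N$ with a $\C$-linear map $X:N\to N$ of degree one such that
$X(ps)=X(p)s+pX(s)$ for $p\in\cP$ and $s\in N$. Morphisms are $\cP$-linear,
preserve degrees and commute with $X$.}
\end{Definition}

The $X$-modules form an abelian category. For a bundle $E$, making
$\cP\otimes E(-k)$ into an $X$-module is the same as choosing a covariant
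derivative $E\to\cP_1\otimes E$. Morphisms between such modules are the
invariant homogeneous polynomials. Our aim is to extend the rule
$\cP\otimes E\mapsto[E]$ to an additive function on all $X$-modules, with values
in $\cK/\cD$.

\begin{Lemma} Let $N$ be an $X$-module, $E$ a bundle, and
$\pi:\cP\otimes E(-k)\to N$ a surjection of graded $\cP$-modules. Then $\pi$ is
a morphism for some covariant derivative on $E$. A covariant derivative on a
subbundle $E'$ for which the restriction of $\pi$ is a morphism can be extended
to one of this kind.
\label{lemma:lift}
\end{Lemma}

\begin{proof} Write $E=E'\oplus E''$ and extend the given derivative to any
$\nabla$ on $E$. The map $X\pi-\pi\nabla:E\to N_{k+1}$ is $R$-linear and
vanishes on $E'$. As $E''$ is projective, this map equals $\pi A$ for some
$A:E\to\cP_1\otimes E$ vanishing on $E'$. Take $\nabla+A$.
\end{proof}

Write $\Tor_i(N):=\Tor_i^{\cP}(N,R)$, where $R=\cP/\cP_{\geq1}$. The Koszul
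resolution of $R$ shows that $\Tor_i(N)_j$ is the homology of
\begin{equation}
\Lambda^{i+1}\otimes N_{j-i-1}\to\Lambda^i\otimes N_{j-i}\to
\Lambda^{i-1}\otimes N_{j-i+1}.
\label{eq:koszul}
\end{equation}
It vanishes for $i>n$. Each $\Tor_i(N)$ is finitely generated over $R$, so it
lives in finitely many degrees.

We call $N$ {\it $k$-linear} if every $\Tor_i(N)$ is projective over $R$ and
concentrated in degree $k+i$. In that case $N$ is generated by the bundle $N_k$.
The kernel $\Omega N$ of $\cP\otimes N_k(-k)\to N$ satisfies
$\Tor_i(\Omega N)=\Tor_{i+1}(N)$, so it is $(k+1)$-linear. Iterating, we get an
exact sequence
\begin{equation}
0\to L_n\xrightarrow{\partial_n}\cdots\xrightarrow{\partial_1}L_0
\xrightarrow{\partial_0}N\to0,\qquad L_i=\cP\otimes E_i(-k-i).
\label{eq:res}
\end{equation}
A resolution of this shape is unique up to isomorphism, since $E_0=N_k$,
$E_1=(\Omega N)_{k+1}$, and so on. If $N$ is an $X$-module, Lemma
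\ref{lemma:lift} gives successively covariant derivatives on $E_0,E_1,\dots$ for
which all the $\partial_i$ are morphisms. We call such a family
{\it admissible}, and we set
\[\chi(N):=\sum_i(-1)^i[E_i]\in\cK/\cD.\]

\begin{Lemma} The class $\chi(N)$ does not depend on the admissible family. It
is additive on short exact sequences of $k$-linear $X$-modules.
\label{lemma:well}
\end{Lemma}

\begin{proof} Two admissible families differ by $\cP$-linear maps
$B_i:L_i\to L_i$ of degree one, with $\partial_0B_0=0$ and
$\partial_iB_i=B_{i-1}\partial_i$ for $i\geq1$. We claim that there are bundle
maps $h_i:E_i\to E_{i+1}$, with $h_{-1}=0$, such that
\[B_i=\partial_{i+1}h_i+h_{i-1}\partial_i.\]
Indeed, by induction $B_i-h_{i-1}\partial_i$ sends $E_i$ into the part of
$\ker\partial_i$ of degree $k+i+1$, and $\partial_{i+1}$ maps $E_{i+1}$
isomorphically onto that part.

We can therefore pass from one family to the other in steps. The $i$-th step
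adds $\partial_{i+1}h_i$ to the derivative on $E_i$ and $h_i\partial_{i+1}$ to
the derivative on $E_{i+1}$. It preserves admissibility, because
$\partial_i\partial_{i+1}=\partial_{i+1}\partial_{i+2}=0$. By Lemma
\ref{lemma:key} it does not change $[E_{i+1}]-[E_i]$ modulo $\cD$.

Now let $0\to N'\to N\to N''\to0$ be exact. By Lemma \ref{lemma:lift} we can
choose the derivative on $N_k$ so that it extends the one on $N'_k$, and we give
$N''_k$ the quotient derivative. Then $[N_k]=[N'_k]+[N''_k]$. By the snake
lemma, $0\to\Omega N'\to\Omega N\to\Omega N''\to0$ is an exact sequence of
$X$-modules. Repeating the argument gives additivity.
\end{proof}

Let $\cF$ be the class of $X$-modules $N$ such that $N_j$ is projective over $R$
for all large $j$.

\begin{Lemma} Let $N\in\cF$. Take $k$ so large that $N_j$ is projective for
$j\geq k$ and $\Tor_i(N)_j=0$ for all $i$ and all $j>k+i$. Then $N_{\geq k}$ is
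$k$-linear, and $\chi(N_{\geq k})$ does not depend on $k$.
\label{lemma:trunc}
\end{Lemma}

\begin{proof} Consider (\ref{eq:koszul}) for $N_{\geq k}$. If $j<k+i$ its middle
term is zero. If $j>k+i$ it is the same complex as for $N$. So
$\Tor_i(N_{\geq k})$ is concentrated in degree $k+i$ for every $i$. It follows
that
\[0\to\Tor_i(N_{\geq k})\to\Lambda^i\otimes N_k\to\Lambda^{i-1}\otimes N_{k+1}
\to\cdots\to N_{k+i}\to0\]
is exact. Hence $\Tor_i(N_{\geq k})$ is projective.

Take an admissible family for $N_{\geq k}$. We have an exact sequence of
$(k+1)$-linear $X$-modules
\[0\to\Omega(N_{\geq k})\to\cP_{\geq1}\otimes E_0(-k)\to N_{\geq k+1}\to0.\]
The resolution (\ref{eq:res}) of the middle term is the Koszul complex, with
bundles $\Lambda^{i+1}\otimes E_0$ and differentials $\iota_v$. The tensor
product connections are admissible for it. By (\ref{eq:derham}) its Euler
characteristic is $[E_0]$. Thus
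$\chi(N_{\geq k+1})=[E_0]-\chi(\Omega(N_{\geq k}))=\chi(N_{\geq k})$.
\end{proof}

We can now state the outcome of this section.

\begin{Theorem} There is a function $\chi$ from $X$-modules to $\cK/\cD$,
additive on short exact sequences, such that
\[\chi(\cP\otimes E)=[E],\qquad \chi(N(k))=\chi(N_{\geq k})=\chi(N)\]
for every connection $E$, every $X$-module $N$ and every integer $k$.
\label{theorem:chi}
\end{Theorem}

\begin{proof} For $N\in\cF$ define $\chi(N):=\chi(N_{\geq k})$ with $k$ large.
By Lemmas \ref{lemma:well} and \ref{lemma:trunc} this is additive on $\cF$, and
it is unchanged by shifts. For $N=\cP\otimes E$ we may take $k=0$, which gives
$[E]$.

We now use Grothendieck's resolution theorem \cite[Theorem II.7.6]{W}. It
concerns a full additive subcategory of an abelian category that is closed under
extensions and kernels of epimorphisms. If every object has a finite resolution
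by objects of the subcategory, then additive functions on the subcategory extend
uniquely.

The class $\cF$ has both closure properties. Any $X$-module $N$ is a quotient of
a finitely generated graded free $\cP$-module. This becomes an $X$-module mapping
onto $N$ if we define $X$ on each generator by lifting its value in $N$. Doing
this $n$ times, we reach a kernel that lies in $\cF$ by (R3). So $\chi$ extends,
and by uniqueness the extension is unchanged by shifts. Finally, $N/N_{\geq k}$
vanishes in large degrees, so it lies in $\cF$ and has $\chi=0$.
\end{proof}

\section{Reduction to Dirac pairs}

We first show that $\chi$ ignores whatever happens on the null cone $q=0$.

\begin{Lemma} If an $X$-module $N$ is killed by a power of $q$, then
$\chi(N)=0$.
\label{lemma:null}
\end{Lemma}

\begin{proof} Since $Xq=0$, the submodules $q^jN$ are $X$-modules. By additivity
we may assume that $qN=0$. Let $\cQ:=\cP/q\cP$. Its graded pieces are vector
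bundles, because multiplication by $q$ is injective on each fibre. For any
connection $E$ the sequence
\begin{equation}
0\to\cP\otimes E(-k-2)\xrightarrow{q}\cP\otimes E(-k)\to\cQ\otimes E(-k)\to0
\label{eq:Q}
\end{equation}
gives $\chi(\cQ\otimes E(-k))=0$.

For large $k$ the module $N_{\geq k}$ is generated in degree $k$. By Lemma
\ref{lemma:lift} there is a surjective morphism
$\cQ\otimes E(-k)\to N_{\geq k}$. Its kernel $N'$ satisfies $qN'=0$ and
$\chi(N')=-\chi(N)$, so we may replace $N$ by $N'$. After $n$ such replacements
$N$ lies in $\cF$, by (R3). Truncating, we may assume that $N$ is $k$-linear.

We continue the replacements, now taking $E=N_k$. By (\ref{eq:Q}), the module
$\cQ\otimes E(-k)$ has $\Tor_0=E$ in degree $k$, $\Tor_1=E$ in degree $k+2$, and
no higher $\Tor$. Its $\Tor_0$ maps isomorphically to $\Tor_0(N)$. Its $\Tor_1$
maps to zero in $\Tor_1(N)$, which lives in degree $k+1$. The long exact
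sequence therefore gives
\[0\to\Tor_2(N)\to\Tor_1(N')\to E(-k-2)\to0\]
and $\Tor_i(N')\cong\Tor_{i+1}(N)$ for $i=0$ and for $i\geq2$. So $N'$ is
$(k+1)$-linear. If the resolution (\ref{eq:res}) of $N$ has length $\ell\geq2$,
that of $N'$ has length $\ell-1$.

We are left with an exact sequence of $X$-modules
\[0\to\cP\otimes E_1(-k-1)\xrightarrow{\partial}\cP\otimes E_0(-k)\to N\to0.\]
As $qN=0$, multiplication by $q$ on the middle term takes values in the image of
$\partial$. Thus $\partial':=\partial^{-1}q$ is a morphism
$\cP\otimes E_0(-k-2)\to\cP\otimes E_1(-k-1)$. Both $\partial$ and $\partial'$
are invariant and linear in $v$. We have $\partial\partial'=q$, and
$\partial'\partial=q$ because $\partial$ is injective. Hence $E_0,E_1$ is a
Dirac pair, and $\chi(N)=[E_0]-[E_1]\equiv0$.
\end{proof}

\begin{Theorem} Let $E$ and $F$ be connections, not necessarily unitary. Suppose
that there is an invariant isomorphism $u:E\to F$ over $SM$ such that $u$ and
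$u^{-1}$ have finite degree. Then $[E]\equiv[F]$.
\label{theorem:poly}
\end{Theorem}

\begin{proof} Let $\cP':=\cP[q^{-1}]$. Consider a graded $\cP'$-module $U$ with
an operator $X$ as above. A {\it lattice} in $U$ is an $X$-module contained in
$U$ that generates it over $\cP'$. If $N$ and $N'$ are lattices, then
$q^mN\subset N'$ for some $m$, and $N'/q^mN$ is killed by a power of $q$. Since
$q^mN\cong N(-2m)$, Lemma \ref{lemma:null} gives $\chi(N)=\chi(N')$. When $U$
has a lattice, we call this common value $\chi(U)$. It is additive on direct
sums and unchanged by shifts, and $\chi(\cP'\otimes E)=[E]$.

Split $u=u_e+u_o$ and $u^{-1}=w_e+w_o$ into even and odd parts. By Lemma
\ref{lemma:hom}, these extend to maps between $\cP'\otimes E$ and
$\cP'\otimes F$ that commute with $X$. Dividing by powers of $q$, we arrange
that $u_e,w_e,u_o,w_o$ have degrees $0,0,1,-1$. Put $a:=w_eu_e$ and $b:=u_ew_e$.
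The even parts of $u^{-1}u=\Id$ and $uu^{-1}=\Id$ give
\begin{equation}
w_ou_o=\Id-a,\qquad u_ow_o=\Id-b.
\label{eq:odd}
\end{equation}
Consequently all four maps intertwine $a$ and $b$.

The coefficients of the characteristic polynomials of $a$ and $b$ are first
integrals of the geodesic flow. The flow is transitive, so they are constant.
Thus $a$ and $b$ are annihilated by a polynomial $t^mf(t)\in\C[t]$ with
$f(0)\neq0$, and
\[\cP'\otimes E=\ker f(a)\oplus\ker a^m,\qquad
\cP'\otimes F=\ker f(b)\oplus\ker b^m.\]
The summands are graded and preserved by $X$. The projections of $\cP\otimes E$
and $\cP\otimes F$ are lattices in them.

On the first summands $a$ and $b$ are invertible, so $u_e$ is an isomorphism
$\ker f(a)\to\ker f(b)$. On the second summands $\Id-a$ and $\Id-b$ are
invertible, so by (\ref{eq:odd}) the map $u_o$ is an isomorphism
$\ker a^m\to(\ker b^m)(1)$. Hence $\chi(\cP'\otimes E)=\chi(\cP'\otimes F)$.
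\end{proof}

Suppose now that $E$ and $F$ are unitary and have the same Wilson loops.
Theorems \ref{theorem:livsic}, \ref{theorem:finite} and \ref{theorem:poly} give
a Dirac pair with $[W^+]-[W^-]=[E]-[F]$. Add to it the pair in
(\ref{eq:derham}) and the same pair with its grading reversed. The difference is
unchanged, and $W^+$ now has the form $E\oplus G$. Conversely, the members of a
Dirac pair have the same Wilson loops, and Wilson loops are additive on $\cK$.
This proves our main result.

\begin{Theorem} Let $(M,g)$ be a closed connected real-analytic Riemannian
manifold of negative curvature, and let $E$ and $F$ be real-analytic unitary
connections over $M$. Then $E$ and $F$ have the same Wilson loops if and only if
there are a real-analytic Dirac pair $W^\pm$, given by {\rm (\ref{eq:Z})}, and a
real-analytic connection $G$ such that
\[[W^+]=[E]+[G],\qquad [W^-]=[F]+[G].\]
In particular, $E$ is transparent if and only if this holds with $F$ the trivial
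connection of the same rank.
\label{theorem:main}
\end{Theorem}

\begin{Remark}{\rm Unitarity was only used to produce $u$. By \cite{PS}, smooth
solutions of $Xu+Au=0$ have finite degree for any matrix $A$ of complex
$1$-forms. Theorem \ref{theorem:poly} therefore also applies to analytic
$GL(r,\C)$-connections on the trivial bundle whose cocycles over the geodesic
flow are smoothly cohomologous.

Analyticity enters through (R1) and (R3). The quotients $q^jN/q^{j+1}N$ in Lemma
\ref{lemma:null} can jump in rank over $M$, and over $C^\infty(M)$ we have no
finite resolutions for them. We do not know whether Theorem \ref{theorem:main}
holds for smooth data, where Theorem \ref{theorem:smooth} is all that we prove.
Nor do we know when $G$ and $W^\pm$ can be chosen unitary.}
\end{Remark}

\end{document}
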